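\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\BMO}{\operatorname{BMO}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\size}{\operatorname{size}}

\title[Entangled multiresolutions]{Entangled multiresolutions: $T1$ and weights for general dilation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

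\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove a $T1$ theorem for non-convolution singular integrals associated with any multi-parameter group of diagonal dilations that contains an expanding one-parameter subgroup. The kernels are only H\"older continuous, and $T1$ need not vanish. The testing conditions characterize the boundedness of the operator together with its partial adjoints, and they imply $L^p(w)$ estimates for every $A_p$ weight of the dilation group. For these groups this settles a problem pointed out by Hyt\"onen, Li, Martikainen and Vuorinen. The proof extends the flag multiresolutions of Foster, Li and Martikainen to general dilations and combines them with a covering lemma of Journ\'e--Pipher type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A real $n\times k$ matrix $\Lambda=(\lambda_{ij})$ defines a $k$-parameter group of dilations on $\R^d=\R^{d_1}\times\cdots\times\R^{d_n}$ by
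\begin{equation}\label{eq:dil}
(x_i)_{i=1}^n\mapsto(\delta_1^{\lambda_{i1}}\cdots\delta_k^{\lambda_{ik}}x_i)_{i=1}^n,\qquad \delta_1,\dots,\delta_k>0.
\end{equation}
The identity matrix gives the product dilations. The first entangled example is the Zygmund group $(sx_1,tx_2,stx_3)$, and the next one to keep in mind is $(sx_1,tx_2,stx_3,st^2x_4)$.

Convolution operators adapted to \eqref{eq:dil} were bounded in $L^2$ by Nagel and Wainger \cite{NW} and in $L^p$ by Ricci and Stein \cite{RS}. Much more is known for product dilations. Journ\'e \cite{Jo1} introduced non-convolution operators and proved a $T1$ theorem, R.~Fefferman \cite{Fe2} obtained weighted estimates, and dyadic proofs were found in \cite{Ma,Ou}. For Zygmund dilations, the weighted theory of convolution operators is due to Fefferman and Pipher \cite{FP}. Hyt\"onen, Li, Martikainen and Vuorinen \cite{HLMV} extended it to non-convolution operators under conditions of the type $T1=0$. About the general groups \eqref{eq:dil} they remark that \emph{``it seems that neither a weighted theory nor a $T(1)$ criterion for non-convolution operators is available on this level of generality''}. They also note that the kernels treated so far are either exactly invariant or given indirectly by a series.

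Recently Foster, Li and Martikainen \cite{FLM} proved a $T1$ theorem with paraproducts and optimal weights for bi-parameter flag singular integrals. In this paper we adapt their multiresolution idea to solve the above problem whenever \eqref{eq:dil} contains a one-parameter subgroup that expands all the variables. This holds, for instance, if $\Lambda$ has non-negative entries and no zero row.

It costs nothing to work a little more generally. A rectangle is a product $R=R^1\times\cdots\times R^n$ of cubes, and its \emph{shape} is the vector $(\log_2\ell(R^i))_i$. Throughout the paper we fix
\[
\text{a polyhedral convex cone $\Gamma\subset\R^n$ containing a line $\R\rho$ with all $\rho_i\ge1$.}
\]
For \eqref{eq:dil} the cone is the column space of $\Lambda$, and for flags it is $\{z_1\le\cdots\le z_n\}$. We write $w\in A_{p,\Gamma}$ if
\[
\sup_R\,\ave{w}_R\ave{w^{1-p'}}_R^{p-1}<\infty,
\]
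where $R$ runs over the rectangles with shape in $\Gamma$ and $\ave{w}_R$ is the average of $w$ over $R$. These classes are in general larger than the strong $A_p$ classes, so the product theory does not reach them.

\subsection{Basic dyadic entangled multiresolutions}
The flag multiresolution of \cite{FLM} uses only flag rectangles, at the price of losing cancellation in some variables. In Section \ref{sec:multi} we do the same for every $\Gamma$. We close $\Gamma$ under coordinatewise maxima, which does not change the weights. Then we send each product scale $z\in\Z^n$ to the largest permitted scale $v\le z$. The product martingale differences that are sent to the same $v$ add up to averages in some variables and stay cancellative in the others. The result is an orthonormal Haar basis $\cH$, which for flags is that of \cite{FLM}.

For a finite $\cU\subset\cH$ let $\sh\cU$ be the union of the supports of its members. We define
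\[
\|b\|_{\BMO_\Gamma}:=\sup_{\cU}\Big(\frac1{|\sh\cU|}\sum_{h\in\cU}|\ave{b,h}|^2\Big)^{1/2}.
\]
For $\Gamma=\R^n$ this is the dyadic product $\BMO$ of Chang and Fefferman \cite{CF}.

\subsection{The $T1$ theorem}
Our singular integrals, called $\Gamma$-SIOs, are defined in Section \ref{sec:kernels} by size and H\"older estimates for their full and partial kernels. The size function contains a decay factor read off from $\Gamma$. In the Zygmund case this factor is $\min(1,|x_1x_2|/|x_3|)$, and for flags it reproduces the size function of \cite{FLM}. Logarithmic losses are allowed.

\begin{mainthm}\label{thm:A}
Let $T$ be a $\Gamma$-SIO that is bounded on $L^2$. Then for $f\in L^2$ we have
\[
\|Tf\|_{L^p(w)}\lesssim\|f\|_{L^p(w)},\qquad 1<p<\infty,\quad w\in A_{p,\Gamma},
\]
and $\|Tf\|_{\BMO_\Gamma}\lesssim\|f\|_{\infty}$.
\end{mainthm}

For $J\subset[n]:=\{1,\dots,n\}$ the partial adjoint $T_J$ is obtained by interchanging the input and the output in the variables $x_j$, $j\in J$.

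\begin{mainthm}\label{thm:B}
Suppose that all $T_J$, $J\subset[n]$, are $\Gamma$-SIOs. The following conditions, each required for all $J$, are equivalent.
\begin{enumerate}
\item[(i)] We have $\|T_J1_Q\|_{\BMO_\Gamma}\lesssim1$ for all rectangles $Q$ with dyadic rational vertices and shape $\lceil u\rceil$, $u\in\Gamma$.
\item[(ii)] For all $P\subset[n]$ and all product Haar functions $h_Q,h_Q'$ on a dyadic rectangle $Q$ in the variables outside $P$, the function $\ave{T_J(1\otimes h_Q),h'_Q}$ of the variables in $P$ is uniformly in dyadic product $\BMO$.
\item[(iii)] $T_J$ is bounded on $L^2$.
\item[(iv)] $T_J$ is bounded on $L^p(w)$ for all $1<p<\infty$ and $w\in A_{p,\Gamma}$.
\end{enumerate}
\end{mainthm}

For $P=[n]$ condition (ii) says that $T_J1$ is in product $\BMO$. For $P=\emptyset$ it is understood as the weak boundedness property $|\ave{T_Jh_Q,h_Q'}|\lesssim1$. The unweighted implication from (ii) to (iii) is a version of the product $T1$ theorem \cite{Jo1,Ma,Ou}, and we include a proof only because our hypotheses are phrased differently. The point of Theorem \ref{thm:B} is that the testing conditions give all the weights of the dilation group, and that the adapted condition (i) is necessary.

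We comment on the scope. As in \cite{Jo1}, our partial kernels are measured in operator norm. The papers \cite{FLM,HLMV} test them on indicators and atoms, and we do not claim that their classes are formally contained in ours. We do not prove a representation theorem, and we do not treat groups without an expanding direction.

\subsection{About the proof}
The usual way to handle $T1\ne0$ is to create cancellation by adding and subtracting averages. It is observed in \cite{FLM} that this can produce rectangles on which the weight is not controlled. Their remedy is to give up the cancellation in a variable whenever only about $N$ scales of it are relevant, $N$ being the complexity. This loses a power of $N$, which is affordable.

For flags the relevant scales are found by comparing two side lengths. For general $\Gamma$ this is not enough, since fixing the third side of a Zygmund rectangle, say, leaves infinitely many shapes. We count the scales at each point instead. Lemma \ref{lem:cover}, based on the covering arguments of Journ\'e \cite{Jo2} and Pipher \cite{Pi}, splits a Haar sum into pieces, in each of which some sides are frozen. The remaining sides can be enlarged by $2^N$ at a total cost polynomial in $N$. In the frozen variables we then use only the size of the kernel. In the others we use unweighted boundedness, and there is enough room to fit rectangles on which the weight is controlled. Averages are added and subtracted only in unweighted estimates.

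\section{Preliminaries on entangled rectangles and weights}

For $B\subset[n]$ we write $X_B=\prod_{i\in B}\R^{d_i}$, and $x_B$, $R_B$ for the corresponding parts of a point or a rectangle. The space $X_\emptyset$ is a point of measure one. Inequalities, maxima $\vee$ and ceilings of vectors are coordinatewise, and $cR$ is the concentric dilate of $R$. Implicit constants may depend on $\Gamma$, the dimensions, the exponents, the constants of $T$ and the characteristic of the weight.

The strong maximal operator is denoted by $M$. We freely use its unweighted scalar and $\ell^2$-valued $L^q$ bounds, and the multi-parameter dyadic Littlewood--Paley inequality. We also need Solyanik's estimate \cite{So}, see also \cite{HP}:
\begin{equation}\label{eq:sol}
|\{M1_E\ge1-\epsilon\}|\le(1+C\epsilon^{1/d})|E|,\qquad0<\epsilon<1/2.
\end{equation}

Let $L$ consist of the finite maxima of elements of $\Gamma$. It is closed under $\vee$ and invariant under $\R\rho$. For $z\in\R^n$ put $\tau_i(z)=\max\{u_i\colon u\in\Gamma,\ u\le z\}$. Then $\tau(z)$ is the largest element of $L$ below $z$, and it is a maximum of $n$ elements of $\Gamma$. The set
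\[
\{\theta\in[0,\infty)^n\colon u_i\le\theta\cdot u\text{ for all }u\in\Gamma\}
\]
is a non-empty polytope, since its members satisfy $\theta\cdot\rho=\rho_i$. Let $\Theta_i$ be the finite set of its vertices. Linear programming duality gives
\begin{equation}\label{eq:LP}
\tau_i(z)=\min_{\theta\in\Theta_i}\theta\cdot z.
\end{equation}
We put $\bL=\{\lceil u\rceil\colon u\in L\}\subset\Z^n$. For $\theta\in\Theta_i$ we have
\begin{equation}\label{eq:theta}
u_i\le\theta\cdot u\quad\text{if }u\in L,\qquad v_i<\theta\cdot v+1\quad\text{if }v\in\bL.
\end{equation}

A rectangle is \emph{admissible} if its shape is in $L\cup\bL$. Let $M_\Gamma$ be the maximal operator over the admissible rectangles, and write $w\in A_{1,\Gamma}$ if $M_\Gamma w\lesssim w$. Given a dyadic grid in each $\R^{d_i}$, let $\cD_v$ be the dyadic rectangles of shape $v\in\Z^n$ and $E_v=\prod_iE^i_{v_i}$ the associated conditional expectation.

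\begin{lem}\label{lem:weights}
Let $1\le p<\infty$ and $w\in A_{p,\Gamma}$. Then $w$ satisfies the $A_p$ condition on all admissible rectangles. For some $r>1$ we have $\ave{w^r}_R\lesssim\ave{w}_R^r$ for all admissible $R$, and $w^r\in A_{p,\Gamma}$.
\end{lem}

\begin{proof}
For $p>1$ the $A_p$ condition on $\cD_v$ is equivalent to the boundedness of $E_v$ on $L^p(w)$. It holds for $v=\lceil u\rceil$, $u\in\Gamma$, because a rectangle of shape $\lceil u\rceil$ lies in one of shape $u+\rho$ and comparable measure. Every element of $\bL$ is a maximum of $n$ such vectors, and $E_vE_{v'}=E_{v\vee v'}$. As the grids are arbitrary, the first claim follows.

For fixed $u\in L$ the rectangles of shapes $u+t\rho$, $t\in\R$, are the balls of an anisotropic quasi-metric. A linear change of variables makes it independent of $u$. The one-parameter reverse H\"older inequality \cite{Ca}, applied to $w$ and also to $w^{1-p'}$ if $p>1$, gives the other claims.
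\end{proof}

\section{Basic dyadic entangled multiresolutions}\label{sec:multi}

\subsection{Haar functions}
A pair $(A,v)$ with $A\subset[n]$ and $v\in\bL$ is \emph{maximal} if every $u\in\bL$ with $u_A\le v_A$ satisfies $u\le v$. In this case $A\ne\emptyset$, and $v_A$ determines $v$.

\begin{lem}\label{lem:cells}
The cells $\{z\in\Z^n\colon z_A=v_A,\ z_i>v_i\text{ for }i\notin A\}$ of the maximal pairs partition $\Z^n$. If $(A,v)$ is maximal and $i\notin A$, then some $\theta\in\Theta_i$ vanishes outside $A$ and satisfies $\theta\cdot v\le v_i$.
\end{lem}

\begin{proof}
If $z$ is in the cell of a maximal pair $(A,v)$, then $v$ is the largest element of $\bL$ below $z$. Thus $v=\lceil\tau(z)\rceil$ and $A=\{i\colon v_i=z_i\}$, and the cells are disjoint.

Conversely, let $z\in\Z^n$ and define $v$ and $A$ by these formulas. Suppose that $u\in L$ satisfies $u_A\le v_A$ and $u\not\le v$. Choose $t\ge0$ with $\max_i(u_i-t\rho_i-v_i)\in(0,1]$. Then $\lceil u-t\rho\rceil$ is below $z$ but not below $v$, which is impossible. So $(A,v)$ is maximal.

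For the last claim, note that $\tau_i(z)\le v_i$ on the whole cell, and let $z_j\to\infty$ for all $j\notin A$ in \eqref{eq:LP}.
\end{proof}

Let $\Delta^i_s=E^i_{s-1}-E^i_s$. The sum of the projections $\prod_i\Delta^i_{z_i}$ over the cell of $(A,v)$ is $\prod_{i\in A}\Delta^i_{v_i}\prod_{i\notin A}E^i_{v_i}$. For a cube $I$ we write $h_I$ for any of its cancellative Haar functions, and $h_I^0=|I|^{-1/2}1_I$. It follows that the functions
\[
h=\bigotimes_{i\in A}h_{R^i}\otimes\bigotimes_{i\notin A}h^0_{R^i},\qquad R\in\cD_v,\quad(A,v)\text{ maximal},
\]
form an orthonormal basis $\cH$ of $L^2$. We write $R=R(h)$ and call $A$ the type of $h$. Let $f^A$ be the part of the expansion of $f$ that is of type $A$. The maximality of the pairs gives
\begin{equation}\label{eq:EfA}
E_uf^A=\prod_{i\in A}E^i_{u_i}f^A,\qquad u\in\bL.
\end{equation}
Indeed, both operators annihilate a function $h$ of type $A$ and shape $v$ unless $u_i<v_i$ for all $i\in A$. In that case $u\le v$, and both fix $h$.

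\subsection{Square functions}
We define
\[
S_\Gamma f=\Big(\sum_{h\in\cH}|\ave{f,h}|^2\frac{1_{R(h)}}{|R(h)|}\Big)^{1/2}.
\]
Applying the Littlewood--Paley inequality to $f^A$ in the variables $x_A$ gives
\begin{equation}\label{eq:LPq}
\|f\|_q\lesssim\|S_\Gamma f\|_q,\qquad1<q<\infty.
\end{equation}
We also need a larger square function. For a Hilbert space valued function $g$ of $x_i$ let
\[
\cJ_ig=\big(g,(\ave{g,h_I}h_I^0)_I\big),
\]
which is again Hilbert space valued. Put $\widetilde Sf=\sum_A|(\prod_{i\in A}\cJ_i)f^A|$, so that $|f|\le\widetilde Sf$.

\begin{prop}\label{prop:square}
For $w\in A_{2,\Gamma}$ and $f\in L^2$ we have
\[
\|\widetilde Sf\|_{L^2(w)}\lesssim\|S_\Gamma f\|_{L^2(w)}\lesssim\|f\|_{L^2(w)}.
\]
\end{prop}

\begin{proof}
For any weight $\omega$ on $\R^{d_i}$, any $r>1$ and any finite Haar sum $g$ we have
\begin{equation}\label{eq:wilson}
\int|\cJ_ig|^2\omega\lesssim_r\sum_I|\ave{g,h_I}|^2\ave{\omega^r}_I^{1/r}.
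\end{equation}
This is a weak form of an inequality of Wilson \cite{Wi}, and it has the following short proof. Only $\int|g|^2\omega$ needs an argument. For $|t|\le1$ we have
\[
\frac12\sum_\pm|x\pm y|^2(1\pm t)^{1/r}\le(1-c_rt^2)|x|^2+|y|^2+2|t||x||y|\le|x|^2+C_r|y|^2.
\]
Hence bisecting a box $I$ increases the total of $|I|\,|\ave{g}_I|^2\ave{\omega^r}_I^{1/r}$ by at most $C_r|I||y|^2\ave{\omega^r}_I^{1/r}$, where $\pm y$ is the change in the average of $g$. We pass from a cube to its children by $d_i$ bisections and add up.

Now apply \eqref{eq:wilson} successively in the variables of $A$, and H\"older's inequality in the others. By Lemma \ref{lem:weights}, for $r$ close to $1$ we obtain
\[
\int(\widetilde Sf)^2w\lesssim\sum_h|\ave{f,h}|^2\ave{w^r}_{R(h)}^{1/r}\lesssim\sum_h|\ave{f,h}|^2\ave{w}_{R(h)}=\int(S_\Gamma f)^2w.
\]
Fatou's lemma extends this from finite sums to all $f\in L^2$. The same estimate for $w^{-1}$ gives $\|g\|_{L^2(w^{-1})}^2\lesssim\sum_h|\ave{g,h}|^2\ave{w}_{R(h)}^{-1}$, and the second inequality follows by duality.
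\end{proof}

\subsection{Unions of rectangles and the maximal function}
For flags the next two facts follow by iterating one-parameter results \cite{FLM}, and for Zygmund rectangles they go back to \cite{Fe1}. Here we derive them from the square function, in the range of exponents that we need.

\begin{lem}\label{lem:union}
Let $w\in A_{2,\Gamma}$, and let $\Omega$ be a finite union of admissible rectangles $R$ with $\ave{w}_R\le1$. Then $w(\Omega)\lesssim|\Omega|$.
\end{lem}

\begin{proof}
Each $R$ lies in a rectangle of comparable measure and shape in $\bL$ from one of $3^d$ adjacent dyadic systems. The averages of $w$ over the two rectangles are comparable. We may therefore assume that all the rectangles are dyadic.

For a Hilbert space valued $g\in L^2(\R^{d_i})$ and a dyadic cube $I$ we have
\begin{equation}\label{eq:cww}
|I\cap\{|\cJ_ig|<\gamma|\ave{g}_I|\}|\le e^{-c/\gamma^2}|I|,\qquad0<\gamma<1/2.
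\end{equation}
To see this, project on the direction of $\ave g_I$, so that $g$ is real and $\ave g_I=1$. As in \cite{CWW}, the function $\exp(\lambda(1-g)-C\lambda^2(S_Ig)^2)$ has average at most one over $I$, where $S_I$ is the dyadic square function localized to $I$. The choice $\lambda=1/(4C\gamma^2)$ gives \eqref{eq:cww}.

Let $f$ be the indicator of $\Omega\cap\{w\le2\}$. For each of our rectangles $\ave f_R\ge1/2$, and so $|\ave{f^A}_R|\ge2^{-n-1}$ for some $A$. By \eqref{eq:EfA}, at every point of $R$ the average of $f^A$ over $R_A$ equals $\ave{f^A}_R$. We replace the averages over $R^i$, $i\in A$, by $\cJ_i$ one at a time, using \eqref{eq:cww} at each step. This shows that $G=\{\widetilde Sf<2^{-n-1}\gamma^n\}$ satisfies $|G\cap R|\le ne^{-c/\gamma^2}|R|$. Then \eqref{eq:sol} with $E=\Omega\setminus G$ yields $|G\cap\Omega|\lesssim e^{-c'/\gamma^2}|\Omega|$.

Choose $r>1$ with $w^r\in A_{2,\Gamma}$. Proposition \ref{prop:square} gives $\int(\widetilde Sf)^2w^r\lesssim|\Omega|$. Consequently,
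\[
|\Omega\cap\{w>\lambda\}|\lesssim\big(e^{-c'/\gamma^2}+\gamma^{-2n}\lambda^{-r}\big)|\Omega|.
\]
For large $\lambda$ we take $\gamma=1/\log\lambda$, and integrate in $\lambda$.
\end{proof}

\begin{cor}\label{cor:max}
If $1<p\le2$ and $w\in A_{p,\Gamma}$, then $M_\Gamma$ is bounded on $L^p(w)$.
\end{cor}

\begin{proof}
Let $g=|f|w^{1/p}$. By the reverse H\"older inequality for $w^{1-p'}$ there is $s\in(1,p)$ with $\ave{|f|}_R\ave{w}_R^{1/p}\lesssim\ave{g^s}_R^{1/s}$ for all admissible $R$. Take finitely many such $R$ with $\ave{|f|}_R>1$, and let $\Omega_j$ be the union of those with $2^{j-1}<\ave w_R\le2^j$. Lemma \ref{lem:union} gives
\[
\sum_jw(\Omega_j)\lesssim\sum_j2^j|\{M(g^s)^{p/s}>c2^j\}|\lesssim\|g\|_p^p.
\]
This is the weak type estimate. Since $w\in A_{p_0,\Gamma}$ for some $p_0<p$, interpolation with $L^\infty$ finishes the proof.
\end{proof}

\section{Entangled kernels}\label{sec:kernels}

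\subsection{Full and partial kernel estimates}
From now on we use the standard dyadic grids. A step function is a finite linear combination of indicators of dyadic rectangles, and an operator $T$ is a bilinear form on step functions. We assume that for every non-empty $B\subset[n]$ there is a kernel $K_B(x_B,y_B)$, defined when $x_i\ne y_i$ for all $i\in B$, whose values are bounded operators on $L^2(X_{B^c})$. It must satisfy
\[
\ave{Tf,g}=\iint\ave{K_B(x_B,y_B)f(y_B,\cdot),g(x_B,\cdot)}\ud y_B\ud x_B
\]
whenever, for every $i\in B$, the projections of the supports of $f$ and $g$ to $\R^{d_i}$ have disjoint interiors. The full kernel $K_{[n]}$ is scalar.

Put $\size_B=\prod_{i\in B}|x_i-y_i|^{-d_i}$. For $t\in(0,\infty]^n$ with $t_B$ finite, define the decay factor
\[
D_B(t)=\sup\Big\{\prod_{i=1}^n\min(1,t_i2^{-u_i})^{d_i}\colon u\in L,\ 2^{u_i}\ge t_i\text{ for }i\in B\Big\}.
\]
By the invariance of $L$ under $\R\rho$, changing the $t_i$ by bounded factors changes $D_B(t)$ by a bounded factor. Also $D_\emptyset=1$. Let $\alpha\in(0,1]$ be arbitrarily small, and in particular such that $\alpha\theta_j<1/2$ for all $j$ and all $\theta\in\bigcup_i\Theta_i$.

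\begin{defn}
We call $T$ a \emph{$\Gamma$-SIO} if the kernels of $T$ and $T^*$ satisfy the following.
\begin{enumerate}
\item[(K1)] Let $Q=\prod_{j\notin B}Q^j$, where each $Q^j$ is a cube or all of $\R^{d_j}$. Put $t_i=|x_i-y_i|$ for $i\in B$ and $t_j=\ell(Q^j)$ for $j\notin B$. Then
\[
\|1_QK_B(x_B,y_B)1_Q\|\le C_\sigma D_B(t)^\sigma\size_B,\qquad0<\sigma<1.
\]
\item[(K2)] If $y_B'$ differs from $y_B$ only in the variable $i$ and $|y_i-y_i'|\le|x_i-y_i|/2$, then
\[
\|K_B(x_B,y_B)-K_B(x_B,y_B')\|\lesssim\Big(\frac{|y_i-y_i'|}{|x_i-y_i|}\Big)^\alpha\size_B.
\]
\item[(K3)] If $i\in B$, $\theta\in\Theta_i$ and $g\in L^2(X_{B^c})$, then
\[
\|K_B(x_B,y_B)g\|_2\lesssim\Big(\frac{\prod_{j\in B}|x_j-y_j|^{\theta_j}}{|x_i-y_i|}\Big)^\alpha\size_B\,\Big\|\prod_{j\notin B}|\xi_j|^{-\alpha\theta_j}\widehat g(\xi)\Big\|_2.
\]
\end{enumerate}
\end{defn}

Condition (K3) is H\"older continuity in the variables outside $B$. Rectangles with shape in $\Gamma$ satisfy $\ell(R^i)\le\prod_j\ell(R^j)^{\theta_j}$, so separation in $x_i$ should make the kernel smooth at the corresponding scales of the other variables.

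\subsection{Concrete examples}
For $\Gamma=\R^n$ we have $D_B=1$, and (K3) is contained in (K1). We call these operators \emph{product SIOs}. Every $\Gamma$-SIO is one of them.

In the Zygmund case $L=\{z_3\le z_1+z_2\}$. Here $D_B(t)=\min(1,t_1t_2/t_3)$ if $3\in B$, and $D_B=1$ otherwise. For $B=\{3\}$ condition (K3) reads $\|K_B|\partial_1|^\alpha|\partial_2|^\alpha\|\lesssim|x_3-y_3|^{-1-\alpha}$. Requiring (K1) for all $\sigma<1$ corresponds to the threshold found in \cite{HLMV}, where a fixed decay exponent below one is shown to be insufficient for weighted estimates.

For a general matrix $\Lambda$ of rank $k$, the class contains the following non-convolution analogues of the operators in \cite{RS}. Let $T=\sum_vT_v$ be a finite sum over $v\in\Lambda\Z^k$, where $T_v$ has the kernel $\prod_i2^{-d_iv_i}\phi_v(2^{-v}x,2^{-v}y)$. Assume that the $\phi_v$ are uniformly smooth and supported in $|x-y|\le1$. Assume also that they have integral zero in $x_i$ and in $y_i$ for each $i$ in a set of $k$ independent rows of $\Lambda$.

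To check (K1), only $v$ with $2^{v_i}\ge t_i$ for $i\in B$ matter. Group them by the integers $l_j=\lceil(v_j-\log_2t_j)_+\rceil$. In a group, freeze $x_j,y_j$ when $j\in B$ or $l_j>0$. The remaining cancellative variables determine $v$ up to a bounded error, so Cotlar's lemma applies. It bounds the contribution of the group by $C\size_B\prod_j2^{-d_jl_j}$. For a non-empty group $\prod_j2^{-d_jl_j}\le D_B(t)$, and summing over the groups gives (K1). The same argument gives (K2). It also gives (K3), since the derivatives in (K3) produce the factor $\prod_{j\notin B}2^{-\alpha\theta_jv_j}\le2^{\alpha(\theta_B\cdot v_B-v_i)}$. The constants do not depend on the number of terms.

\section{A covering lemma and unweighted estimates}

\subsection{The covering lemma}

\begin{lem}\label{lem:cover}
Let $\cU\subset\cH$ be finite and $N\ge1$ an integer. There is a partition of $\cU$ into classes $\cU_\kappa$, with sets $B_\kappa\subset[n]$ and dyadic rectangles $I_\kappa\subset X_{B_\kappa}$, such that the following hold.
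\begin{enumerate}
\item[(a)] We have $R(h)_{B_\kappa}=I_\kappa$ for all $h\in\cU_\kappa$.
\item[(b)] The sets $O_\kappa=I_\kappa\times\bigcup_{h\in\cU_\kappa}2^NR(h)_{B_\kappa^c}$ satisfy $\sum_\kappa|O_\kappa|\lesssim N^{2n}|\sh\cU|$.
\item[(c)] If $h\in\cU_\kappa$ has shape $v$, $i\notin B_\kappa$ and $\theta\in\Theta_i$ vanishes outside $B_\kappa$, then $\theta\cdot v\ge v_i+N$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove (a) and (b), with $N^n$ in place of $N^{2n}$, for an arbitrary finite family of dyadic rectangles with union $\Omega_0$. We use induction on $n$, the case $n=0$ being trivial.

Let $\Omega_i$ be the union of the dyadic rectangles in which $\Omega_{i-1}$ has density greater than $1/2$. Then $|\Omega_i|\lesssim|\Omega_0|$. Write $I^{(N)}$ for the $N$th ancestor of a cube, and let $R_{(i)}$ be $R$ with its first $i$ sides replaced by their $N$th ancestors. The rectangles with $R_{(n)}\subset\Omega_n$ form one class with $B=\emptyset$. For this class $|O|\lesssim|\Omega_n|$, since $2^NR\subset3R_{(n)}$.

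For any other $R$, let $i$ be the first index with $R_{(i)}\not\subset\Omega_i$. Fix $i$. For a dyadic cube $I\subset\R^{d_i}$ let $Y_I$ be the set of points $x'$ in the other variables with $I\times\{x'\}\subset\Omega_{i-1}$. A point of $\Omega_{i-1}$ belongs to at most $N$ of the sets $I\times(Y_I\setminus Y_{I^{(N)}})$, and so
\[
\sum_I|I|\,|Y_I\setminus Y_{I^{(N)}}|\le N|\Omega_{i-1}|.
\]
Suppose that $R$ has index $i$ and $R_{(i-1)}=I\times S$. Then $S\subset Y_I$ and $|S\cap Y_{I^{(N)}}|\le|S|/2$. By the strong maximal theorem the union of all such $S$ has measure $\lesssim|Y_I\setminus Y_{I^{(N)}}|$. For each $(i,I)$ we apply the induction hypothesis to the projections of these $R$ to the other variables, and add $i$ to the resulting sets $B$. This completes the induction.

To arrange (c), consider a class with set $B$. If (c) fails for $h$, $i$ and $\theta$, then $\theta\cdot v-N<v_i<\theta\cdot v+1$ by \eqref{eq:theta}. Here $\theta\cdot v$ is constant on the class, so there are $\lesssim N$ possible pairs $(i,v_i)$. Remove these $h$ from the class, choose one $i$ for each, and sort them according to $(i,R(h)^i)$ into new classes with the sets $B\cup\{i\}$. The new sets $O$ lie in the old one and have overlap $\lesssim N$. We repeat this for the new classes, and the process ends after at most $n$ rounds.
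\end{proof}

\subsection{Tail estimates}
In the rest of this section and in the next one, $T$ is an $L^2$ bounded $\Gamma$-SIO. For a dyadic rectangle $I\subset X_B$ and $m=(m_i)_{i\in B}$ with $m_i\in\Z^{d_i}\setminus\{0\}$ we write
\[
I\dotplus m=\prod_{i\in B}(I^i+m_i\ell(I^i)),\qquad|m|=\max_i|m_i|,\qquad\mu(m)=\prod_{i\in B}|m_i|^{-d_i},
\]
where $|m_i|$ is the maximum norm. For $B=\emptyset$ we set $|m|=\mu(m)=1$. The next lemma shows that we have decay also in the variables where cancellation was given up.

\begin{lem}\label{lem:decay}
Let $B\ne\emptyset$, and let $a$ be a finite linear combination of functions $h\in\cH$ with $R(h)_B=I$. If all $|m_i|\ge2$, then for some $c>0$
\[
\|Ta(x_B,\cdot)\|_2\lesssim\mu(m)|m|^{-c}|I|^{-1/2}\|a\|_2,\qquad x_B\in I\dotplus m.
\]
\end{lem}

\begin{proof}
After splitting $a$ into boundedly many parts, we may assume that all $h$ have the same type $A$ and the same factor $h_B$ in the variables $x_B$. Thus $a=h_B\otimes g$. Let $\lambda=\max_{j\in A\cap B}|m_j|$, with $\lambda=1$ if $A\cap B=\emptyset$. By (K1), (K2) and the cancellation of $h_B$, the estimate holds with $\lambda^{-\alpha}$ in place of $|m|^{-c}$.

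Choose $i$ with $|m_i|=|m|$. If $i\in A$, we are finished. Otherwise we split again, so that Lemma \ref{lem:cells} gives the same $\theta\in\Theta_i$ for all $h$. For $0\le s<1/2$ we have the one-parameter inequality
\[
\Big\||\xi|^{-s}\sum_Jc_J\widehat{h_J}\Big\|_2^2\lesssim\sum_J\ell(J)^{2s}|c_J|^2.
\]
Indeed, for $s>0$ its dual follows from the Gagliardo formula for the $\dot H^s$ norm and $|\ave{\varphi,h_J}|^2\le|J|^{-1}\iint_{J\times J}|\varphi(x)-\varphi(y)|^2$. We apply it in the variables $j\notin B$ with $\theta_j>0$, all of which belong to $A$. As $\theta\cdot v\le v_i$ for all the shapes involved, we get
\[
\Big\|\prod_{j\notin B}|\xi_j|^{-\alpha\theta_j}\widehat g\Big\|_2\lesssim\Big(\frac{\ell(I^i)}{\prod_{j\in B}\ell(I^j)^{\theta_j}}\Big)^\alpha\|a\|_2.
\]
Now (K3) gives the estimate with the factor $(\lambda^C/|m|)^\alpha$. The smaller of our two factors is at most $|m|^{-\alpha/(C+1)}$.
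\end{proof}

We recall an estimate of Figiel \cite{Fi} for dyadic cubes in $\R^{d_i}$:
\begin{equation}\label{eq:figiel}
\Big(\sum_I|\ave{f,h^0_{I\dotplus m}-h_I^0}|^2\Big)^{1/2}\lesssim\log(2+|m|)\|f\|_2.
\end{equation}
In fact, the cubes of side $2^s$ contribute $\|E_sf(\cdot+2^sm)-E_sf\|_2^2$ to the sum. This norm is at most $C\sum_{t>s}\min(1,|m|2^{s-t})^{1/2}\|\Delta_tf\|_2$, and Young's inequality gives \eqref{eq:figiel}. The estimate and its dual extend to Hilbert space valued functions, and hence to tensor products.

\begin{prop}\label{prop:tail}
Let $\cU\subset\cH$ be finite, $a=\sum_{h\in\cU}a_hh$ and $\Omega=\sh\cU$. Then $\|Ta\|_1\lesssim|\Omega|^{1/2}\|a\|_2$, and for some $c>0$ and all $N\ge1$
\[
\int_{\R^d\setminus\bigcup_{h\in\cU}2^NR(h)}|Ta|\lesssim2^{-cN}|\Omega|^{1/2}\|a\|_2.
\]
\end{prop}

\begin{proof}
Given $R=R(h)$, define operators in the variable $x_i$ by
\[
\nu_{i,m_i}F=1_{R^i\dotplus m_i}F-\frac{1_{R^i}}{|R^i|}\int_{R^i\dotplus m_i}F\ud x_i,\qquad\pi_i=1-\sum_{|m_i|\ge2}\nu_{i,m_i}.
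\]
Then $\pi_iF$ vanishes for $x_i\notin3R^i$. For $B\subset[n]$ and $m=(m_i)_{i\in B}$ with all $|m_i|\ge2$ put
\[
U_mh=\prod_{i\in B}\nu_{i,m_i}Th,\qquad V_mh=\prod_{i\notin B}\pi_i\prod_{i\in B}\nu_{i,m_i}Th,
\]
and extend these linearly. By Lemma \ref{lem:decay} the series involved converge in $L^2$ for each $h$, and $Ta=\sum_B\sum_mV_ma$.

We claim that $\|U_ma\|_2\lesssim\mu(m)|m|^{-c}\|a\|_2$ for some $c>0$. For $B=\emptyset$ this is the boundedness of $T$. Otherwise write $a=\sum_Ia_I$ according to the value $I$ of $R(h)_B$. We view $Ta_I$ as an $L^2(X_{B^c})$-valued function on $I\dotplus m$ and expand it there as $\sum_lG_{I,l}$, where $l\in\{0,1,\dots\}^B$. In the variable $x_i$ the term $G_{I,l}$ is the average if $l_i=0$, and the martingale difference of depth $l_i-1$ otherwise. Lemma \ref{lem:decay} and the H\"older continuity of $K_B$ in $x_B$ give
\[
\|G_{I,l}\|_2\lesssim\mu(m)\min\big(|m|^{-c},2^{-\alpha\max_il_i}\big)\|a_I\|_2.
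\]
The operator $\nu_{i,m_i}$ fixes the cancellative Haar functions supported in $I^i\dotplus m_i$, and it sends $h^0_{I^i\dotplus m_i}$ to $h^0_{I^i\dotplus m_i}-h^0_{I^i}$. For fixed $l$, each tensor product of the resulting functions comes from a single $I$. The dual of \eqref{eq:figiel} therefore shows that the terms with a given $l$ contribute at most $C\log^n(2+|m|)(\sum_I\|G_{I,l}\|_2^2)^{1/2}$ to $\|U_ma\|_2$. Summing over $l$ proves the claim with a smaller $c$.

Expanding the operators $\pi_i$ writes $V_m$ as a signed sum of the $U_{m'}$, where $m'$ runs over the extensions of $m$ to sets $B'\supset B$. Since $|m'|^{-c}\le\prod_i|m_i'|^{-c/n}$, the claim holds for $V_m$ as well.

The function $V_mh$ is supported where $x_i\in R^i\cup(R^i\dotplus m_i)$ for $i\in B$ and $x_i\in3R^i$ for $i\notin B$. Apply Lemma \ref{lem:cover} with the least integer $N_0$ such that $2^{N_0}\ge2|m|+1$. The supports coming from a class $\cU_\kappa$ lie in boundedly many translates of $O_\kappa$. So the support of $V_ma$ has measure $\lesssim\log^{2n}(2+|m|)|\Omega|$. After decreasing $c$ once more we get
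\[
\|V_ma\|_1\lesssim\mu(m)|m|^{-c}|\Omega|^{1/2}\|a\|_2.
\]
We sum this over all $m$ for the first assertion, and over $2|m|+1>2^N$ for the second.
\end{proof}

\subsection{$L^q$ and $\BMO$ estimates}
We use the standard decomposition from \cite{CF}. For a finite sum $f=\sum f_hh$ with non-zero coefficients, let $\Omega_j=\{S_\Gamma f>2^j\}$ and
\[
\cU_j=\{h\colon|R(h)\cap\Omega_j|>|R(h)|/2\ge|R(h)\cap\Omega_{j+1}|\}.
\]
These collections partition the terms of $f$, and $|\sh\cU_j|\lesssim|\Omega_j|$. If $\cU\subset\cU_j$ and $f_\cU=\sum_{h\in\cU}f_hh$, the vector-valued maximal inequality gives
\begin{equation}\label{eq:atom}
\|S_\Gamma f_\cU\|_q\lesssim\|1_{\sh\cU\setminus\Omega_{j+1}}S_\Gamma f\|_q\lesssim2^j|\sh\cU|^{1/q},\qquad1<q<\infty.
\end{equation}

\begin{cor}\label{cor:Lq}
We have $\|Tf\|_{\BMO_\Gamma}\lesssim\|f\|_\infty$. Moreover, every $L^2$ bounded product SIO is bounded on $L^q$, $1<q<\infty$.
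\end{cor}

\begin{proof}
The first claim is dual to Proposition \ref{prop:tail} for $T^*$. For the second take $\Gamma=\R^n$. We use the $L^2$ bound on the $f_{\cU_j}$ with $j\le l$ and the $L^1$ bound on the others. This gives
\[
|\{|Tf|>2^l\}|\lesssim\sum_{j\le l}4^{j-l}|\Omega_j|+\sum_{j>l}2^{j-l}|\Omega_j|.
\]
For $1<q<2$ it follows that $\|Tf\|_q\lesssim\|S_\Gamma f\|_q\lesssim\|f\|_q$. Duality covers $q>2$.
\end{proof}

\begin{lem}\label{lem:sizeq}
The estimate \textup{(K1)} also holds in the operator norm of $L^q(X_{B^c})$ for every $1<q<\infty$.
\end{lem}

\begin{proof}
Fix $B\ne[n]$, $x_B$, $y_B$, $Q$ and $\sigma<\sigma_1<1$, and put $\delta=D_B(t)$. Let $\chi=\bigotimes_j\chi_j$, where $1_{Q^j}\le\chi_j\le1_{2Q^j}$ and $|\nabla\chi_j|\lesssim1/\ell(Q^j)$. Consider the operator
\[
U=\delta^{-\sigma}\size_B^{-1}\chi K_B(x_B,y_B)\chi
\]
on $X_{B^c}$. Its kernels are obtained in the same way from $K_{B\cup B'}$, $B'\subset B^c$. This holds for almost all $(x_B,y_B)$ by the kernel representations, and for all of them by continuity.

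On the supports of these kernels the relevant vector $t'$ satisfies $t'\lesssim t$ and $t'_B=t_B$. Hence $D_{B\cup B'}(t')\lesssim\delta$. So the $L^2$ norm and the product size constants of $U$ are $\lesssim\delta^{\sigma_1-\sigma}$, while its H\"older constants are $\lesssim\delta^{-\sigma}$. A geometric mean of the size and H\"older estimates gives (K2) with the exponent $\alpha(1-\sigma/\sigma_1)$ and a constant independent of $\delta$. Corollary \ref{cor:Lq} now bounds $U$ uniformly on $L^q$.
\end{proof}

\section{Weighted estimates}

The following is the main estimate of the paper.

\begin{prop}\label{prop:main}
Let $w\in A_{1,\Gamma}$. There is $q\in(2,\infty)$, depending only on $\Gamma$, the dimensions and the characteristic of $w$, with the following property. If $\cU\subset\cH$ is finite, $\ave{w}_{R(h)}\le1$ for all $h\in\cU$ and $a=\sum_{h\in\cU}a_hh$, then
\[
\int|Ta|w\lesssim|\sh\cU|^{1/q'}\|S_\Gamma a\|_q.
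\]
\end{prop}

\begin{proof}
Choose $r\in(1,2)$ with $w^r\in A_{1,\Gamma}$, and $q$ with $\eta:=r/q'>1$. For $j\ge0$ let $F_j=\{w>2^j\}$. We have
\[
\int|Ta|w\le\|Ta\|_1+\sum_{j\ge0}2^{j+1}\int_{F_j}|Ta|.
\]
The first term is bounded by Proposition \ref{prop:tail}. It suffices to prove that
\begin{equation}\label{eq:goal}
\int_{F_j}|Ta|\lesssim(j+1)^{3n}2^{-\eta j}|\sh\cU|^{1/q'}\|S_\Gamma a\|_q.
\end{equation}
Fix $j$, and take an integer $N\sim j+1$ with $2^{-cN}\le2^{-\eta j}$, where $c$ is as in Proposition \ref{prop:tail}.

\textbf{Step 1: reduction to one class.}
Apply Lemma \ref{lem:cover} with $C_0N$ in place of $N$. The integer $C_0$ is fixed in Step 3 and depends only on $\Gamma$ and the dimensions. Write $a=\sum_\kappa a_\kappa$ accordingly. We will show that
\begin{equation}\label{eq:class}
\int_{F_j}|Ta_\kappa|\lesssim N^n2^{-\eta j}|O_\kappa|^{1/q'}\|a_\kappa\|_q.
\end{equation}
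Since $q>2$, \eqref{eq:LPq} gives $\sum_\kappa\|a_\kappa\|_q^q\lesssim\|S_\Gamma a\|_q^q$. Thus \eqref{eq:goal} follows from \eqref{eq:class}, H\"older's inequality and Lemma \ref{lem:cover}(b).

Fix $\kappa$ and write $B=B_\kappa$, $I=I_\kappa$ and $W=\bigcup_{h\in\cU_\kappa}2^NR(h)_{B^c}$. By Proposition \ref{prop:tail} and the choice of $N$, the integral of $|Ta_\kappa|$ over the complement of $2^NI\times W$ satisfies \eqref{eq:class}.

\textbf{Step 2: the frozen variables.}
Cover $2^NI$ by the shells $Z_\beta=\prod_{i\in B}Z^i_{\beta_i}$, $\beta\in\{0,\dots,N\}^B$, where
\[
Z_0^i=4I^i,\qquad Z^i_l=2^{l+2}I^i\setminus2^{l+1}I^i\quad(l\ge1).
\]
Fix $\beta$. Let $K=\prod_{i\in B}2^{\beta_i+2}I^i$ and $B_0=\{i\in B\colon\beta_i\ge1\}$. For $i\in B$ put $t_i=2^{z_i}=2^{\beta_i}\ell(I^i)$, and for $i\notin B$ put $t_i=\infty$. Let $\delta=D_{B_0}(t)$. We apply Lemma \ref{lem:sizeq} to $K_{B_0}$ with $\sigma=1/q'$, and H\"older's inequality in $y_{B_0}$. This yields
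\begin{equation}\label{eq:shell}
\|Ta_\kappa\|_{L^q(Z_\beta\times X_{B^c})}\lesssim\Big(\frac{\delta|I|}{|K|}\Big)^{1/q'}\|a_\kappa\|_q.
\end{equation}
If $B_0=\emptyset$, we use Corollary \ref{cor:Lq} instead. There are at most $(N+1)^n$ shells, so \eqref{eq:class} follows from \eqref{eq:shell} and H\"older's inequality once we know that
\begin{equation}\label{eq:level}
|F_j\cap(K\times W)|\lesssim2^{-rj}\frac{|K|}{\delta|I|}|O_\kappa|.
\end{equation}

\textbf{Step 3: fitting admissible rectangles.}
Choose $u\in L$ that attains the supremum defining $\delta$ up to a factor $2$. Let $v^0\in L$ be such that $\lceil v^0\rceil$ is the shape of some member of $\cU_\kappa$. Since $v^0_B\le z$, replacing $u$ by $u\vee v^0$ does not change the product in the definition of $\delta$. We may therefore assume that
\[
u_B\ge z-1,\qquad\prod_{i\in B}2^{d_i(u_i-z_i)_+}\le2/\delta.
\]
Testing the supremum with $v^0+(N+1)\rho$ shows that $\delta\ge2^{-CN}$. Hence $u_i\le\log_2\ell(I^i)+C_1N$ for $i\in B$, with some $C_1\ge1$.

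Let $h\in\cU_\kappa$ have shape $v$. Define $y_i=u_i$ for $i\in B$ and $y_i=v_i+C_2N$ for $i\notin B$. We estimate $\tau(y)$ from below by \eqref{eq:LP}. Let $\theta\in\Theta_i$. There are three cases.
\begin{itemize}
\item If $\theta$ does not vanish outside $B$, then \eqref{eq:theta} gives $\theta\cdot y\ge v_i-C+cC_2N$. This is at least $v_i+C_1N$ if $C_2$ is large enough.
\item If $\theta$ vanishes outside $B$ and $i\in B$, then $\theta\cdot y=\theta\cdot u\ge u_i$.
\item If $\theta$ vanishes outside $B$ and $i\notin B$, then $\theta\cdot y\ge\theta\cdot v-C\ge v_i+N-C$ by Lemma \ref{lem:cover}(c).
\end{itemize}
As $\tau(y)\le y$, we conclude that
\[
\tau(y)_B=u_B,\qquad v_i+N-C\le\tau_i(y)\le v_i+C_2N\quad\text{for }i\notin B.
\]
Let $\widehat R(h)$ be the rectangle concentric with $R(h)$ and of shape $\tau(y)+C_3\rho\in L$. For large enough $C_3$ it contains $K\times2^NR(h)_{B^c}$. Its part in $X_B$ does not depend on $h$ and has measure $\lesssim|K|/\delta$. We now fix $C_0$ so large that its part in $X_{B^c}$ lies in $2^{C_0N}R(h)_{B^c}$. The union $\widehat\Omega$ of these rectangles then satisfies
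\[
K\times W\subset\widehat\Omega,\qquad|\widehat\Omega|\lesssim\frac{|K|}{\delta|I|}|O_\kappa|.
\]
Finally, $\widehat R(h)$ is admissible and contains $R(h)$. The $A_1$ condition thus gives $\ave{w^r}_{\widehat R(h)}\lesssim\operatorname{ess\,inf}_{R(h)}w^r\le1$. By Lemma \ref{lem:union} we have $\int_{\widehat\Omega}w^r\lesssim|\widehat\Omega|$, and Chebyshev's inequality proves \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The $\BMO_\Gamma$ estimate is in Corollary \ref{cor:Lq}. Let first $w\in A_{1,\Gamma}$, and let $f$ be a finite sum. Split $\cU_j$ into the collections $\cU_{j,l}$ on which $2^{l-1}<\ave w_{R(h)}\le2^l$. On these rectangles $w\ge c2^l$, and so $|\sh\cU_{j,l}|\lesssim|\Omega_j\cap\{w\ge c2^l\}|$. Proposition \ref{prop:main} for the weights $2^{-l}w$, together with \eqref{eq:atom}, gives
\begin{equation}\label{eq:A1}
\int|Tf|w\lesssim\sum_{j,l}2^{j+l}|\sh\cU_{j,l}|\lesssim\sum_j2^jw(\Omega_j)\lesssim\int(S_\Gamma f)w.
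\end{equation}
By Fatou's lemma this holds for all $f\in L^2$.

The rest is extrapolation in the style of Rubio de Francia \cite{RdF}. Let $1<p\le2$, $w\in A_{p,\Gamma}$ and $0\ne g\in L^p(w)$. By Corollary \ref{cor:max} the function
\[
G=\sum_{l\ge0}(2\|M_\Gamma\|_{L^p(w)\to L^p(w)})^{-l}M_\Gamma^l|g|
\]
satisfies $G\ge|g|$, $\|G\|_{L^p(w)}\le2\|g\|_{L^p(w)}$ and $G\in A_{1,\Gamma}$ uniformly in $g$.

For $w\in A_{2,\Gamma}$ we apply this in $L^2(w^{-1})$. By \eqref{eq:A1} and Proposition \ref{prop:square},
\[
\int|Tf||g|\lesssim\int(S_\Gamma f)G\lesssim\|f\|_{L^2(w)}\|g\|_{L^2(w^{-1})}.
\]
This settles $p=2$. For $p<2$ take $g=f$ and $\omega=wG^{p-2}$. On admissible rectangles $\ave{\omega}_R\lesssim\ave{w}_R\ave{G}_R^{p-2}$ and $\ave{\omega^{-1}}_R\le\ave{w^{1-p'}}_R^{p-1}\ave{G}_R^{2-p}$. So $\omega\in A_{2,\Gamma}$, and
\[
\int|Tf|^pw\le\Big(\int|Tf|^2\omega\Big)^{p/2}\Big(\int G^pw\Big)^{1-p/2}\lesssim\int|f|^pw.
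\]
The case $p>2$ follows by duality, since $T^*$ is also a $\Gamma$-SIO.
\end{proof}

\section{The entangled $T1$ theorem}

We first define the pairings in condition (ii). Suppose that in some variables one slot of $T$ contains a cancellative Haar function, while the other contains a bounded function that is constant on the dyadic cubes of a fixed size. We expand the latter into indicators of these cubes. The resulting series converges absolutely, by (K1) and by (K2) in the variable with the largest relative separation. Its sum is the definition of the pairing. For a fixed size of the cubes, it is continuous under bounded pointwise convergence.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, condition (iii) implies (i) and (iv). Clearly (iv) implies (iii).

\textbf{(i) implies (ii).}
A product Haar function on $R$ is a finite linear combination of members of $\cH$ supported in $R$. Hence the $\BMO_\Gamma$ norm dominates the product $\BMO$ norm. An orthant with a dyadic rational vertex is an increasing union of rectangles with the same vertex and shapes $\lceil l\rho\rceil$, $l\to\infty$. So $T_J$ maps indicators of such orthants uniformly into product $\BMO$. The function $|Q|^{1/2}(1\otimes h_Q)$ is a signed sum of boundedly many of these indicators. If $a$ is a finite product Haar sum in $X_P$ whose rectangles have union $\Omega$, we get
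\[
|\ave{T_J(1\otimes h_Q),a\otimes h_Q'}|\lesssim|Q|^{-1/2}|\Omega\times Q|^{1/2}\|a\|_2=|\Omega|^{1/2}\|a\|_2.
\]
This is (ii).

\textbf{(ii) implies (iii).}
We use the decomposition of Figiel \cite{Fi} in each variable. If $f,g$ are finite Haar sums on $\R^{d_i}$, then
\[
f\otimes g=\sum_s(\Delta_sf\otimes\Delta_sg+\Delta_sf\otimes E_sg+E_sf\otimes\Delta_sg)=\Big(\mathcal P+\sum_{m\ne0}\mathcal N_m\Big)(f\otimes g).
\]
Here, writing $f_I=\ave{f,h_I}$ and $I'=I\dotplus m$ and suppressing the sums over Haar signatures,
\begin{align*}
\mathcal P(f\otimes g)&=\sum_I\big[f_Ig_I\,h_I\otimes h_I+f_I\ave{g}_I\,h_I\otimes1+\ave{f}_Ig_I\,1\otimes h_I\big],\\
\mathcal N_m(f\otimes g)&=\sum_I\big[f_Ig_{I'}\,h_I\otimes h_{I'}+f_I\ave{g,h^0_{I'}-h^0_I}\,h_I\otimes h^0_{I'}\\
&\hspace{4cm}+\ave{f,h^0_{I'}-h^0_I}g_I\,h^0_{I'}\otimes h_I\big].
\end{align*}
Now let $f,g$ be finite product Haar sums on $\R^d$, and regard $T$ as a linear functional of $f\otimes g$. We expand $\prod_i\mathcal P^i=\prod_i(1-\sum_{m_i}\mathcal N^i_{m_i})$. This writes $\ave{Tf,g}$ as the term with $\prod_i\mathcal P^i$ plus a signed sum of terms with $\prod_{i\in B}\mathcal N^i_{m_i}$, $B\ne\emptyset$.

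In a term of the second kind the supports are disjoint in all the variables of $B$, and each of these variables carries a cancellative function. By (K1) and (K2) the coefficients are operators on $L^2(X_{B^c})$ of norm $\lesssim\mu(m)|m|^{-\alpha}$. The Cauchy--Schwarz inequality and \eqref{eq:figiel} bound the term by
\[
C\mu(m)|m|^{-\alpha}\log^n(2+|m|)\|f\|_2\|g\|_2,
\]
which is summable in $m$.

The term with $\prod_i\mathcal P^i$ splits according to the sets $P_0$ and $P_1$ of variables in which the constant $1$ occupies the first and the second slot, respectively. Put $P=P_0\cup P_1$, fix Haar functions $h_Q,h'_Q$ in the other variables, and let $F=\ave{f,h_Q}$ and $G=\ave{g,h_Q'}$. We have to estimate
\[
\sum_{R=R_0\times R_1}\ave{T_{P_1}(1\otimes h_Q),h_R\otimes h_Q'}\,c_R,\qquad c_R=\big\langle\ave{F,h_{R_1}}\big\rangle_{R_0}\big\langle\ave{G,h_{R_0}}\big\rangle_{R_1},
\]
where $R_0\subset X_{P_0}$ and $R_1\subset X_{P_1}$. By (ii) and the dyadic product $H^1$--$\BMO$ duality, this is at most $C\|(\sum_R|c_R|^21_R/|R|)^{1/2}\|_1$. The function inside the norm is dominated by
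\[
\Big(\sum_{R_1}(M\ave{F,h_{R_1}})^2\frac{1_{R_1}}{|R_1|}\Big)^{1/2}\Big(\sum_{R_0}(M\ave{G,h_{R_0}})^2\frac{1_{R_0}}{|R_0|}\Big)^{1/2},
\]
whose integral is $\lesssim\|F\|_2\|G\|_2$. Summing over $Q$ gives $C\|f\|_2\|g\|_2$. So $T$ agrees with a bounded operator on finite product Haar sums.

It remains to pass to all step functions. For a dyadic rectangle $R$ and $f=1_R$ put
\[
f_l=\bigotimes_i\Big(1_{R^i}-\frac{|R^i|}{|Q_l^i|}1_{Q_l^i}\Big),
\]
where $Q_l^i$ is a sibling of the $l$th ancestor of $R^i$. Then $f_l$ is a finite product Haar sum and $f_l\to f$ in $L^2$. In the standard grid the cubes $Q^i_l$ escape to infinity. Therefore (K1) gives $\ave{T(f_l-f),g}\to0$ for every step function $g$, and the same is true in the other slot. Taking the two limits one after the other proves (iii).
\end{proof}

\end{document}
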